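# Sakai's theorem in higher degrees, and approximately local derivations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sakai proved that every derivation of a simple unital C\*-algebra $A$ is inner. We prove that the completely bounded Hochschild cohomology $H^n_{cb}(A,A)$ vanishes for every $n\ge1$. The bounded cohomology vanishes in degree two, and in all positive degrees when $A$ is purely infinite. We also determine all separable unital C\*-algebras whose completely bounded cohomology vanishes. As applications, we obtain uniform quantitative versions of the local derivation theorems of Kadison and Mackey, and an Amir–Cambern theorem, for all simple unital C\*-algebras.

## 1. Introduction

### Previous results

Kadison [K2] introduced local derivations in connection with the cohomology of operator algebras. He proved that continuous local derivations of von Neumann algebras are derivations, and Johnson [J3] extended this to C\*-algebras. Mackey [M] proved the analogue for triple derivations of JBW\*-triples. His conjectures for JB\*-triples were settled in [BFP]. The 2-local problem for C\*-algebras was recently settled in [L1, L2].

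The quantitative problem asks whether a map that is close to a derivation at each point is close to a single derivation. Shulman [Sh] proved this for C\*-algebras with $H^2(A,A)=0$; see [SF] for extensions. This leads back to the cohomology itself, where the following is known.

- For von Neumann algebras, $H^n_{cb}(M,M)=0$ by work of Christensen and Sinclair [SS, Chapter 4]. The Kadison–Ringrose conjecture $H^n(M,M)=0$ is proved in the recent preprint [O1].
- For simple unital C\*-algebras, $H^1(A,A)=0$ by Sakai [Sa]. Elliott [E] and Akemann–Pedersen [AP] classified the separable C\*-algebras with only inner derivations.
- Johnson [J1] proved vanishing in degrees two and three for separable unital commutative C\*-algebras.

The von Neumann algebra proofs construct primitives as weak\* limits. For a C\*-algebra such limits take values in $A^{**}$ rather than in $A$. Ricard and Roydor [RR] note that vanishing of $H^n_{cb}(A,A)$ is not available even for separable nuclear algebras. I know of no earlier vanishing theorem for these groups, in any degree $n\ge2$, for an infinite-dimensional separable simple unital C\*-algebra.

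### New results

**Theorem A.** *Let $A$ be a simple unital C\*-algebra.*

1. *$H^n_{cb}(A,A)=0$ for all $n\ge1$. Every completely bounded cocycle $\varphi$ equals $\partial\psi$ for some $\psi$ with $\|\psi\|_{cb}\le2\|\varphi\|_{cb}$.*
2. *If $A$ is purely infinite, then $H^n(A,A)=0$ for all $n\ge1$. For $n\ge2$ one can take $\|\psi\|\le2(n+1)^2\|\varphi\|$.*
3. *$H^2(A,A)=0$. One can take $\|\psi\|\le K_0\|\varphi\|$, where $K_0$ is universal.*

Neither separability nor nuclearity is assumed. Parts (1) and (3) cover UHF algebras, irrational rotation algebras and $C^*_r(\mathbb F_2)$. Part (2) covers the Cuntz algebras and the Calkin algebra.

**Theorem B.** *A separable unital C\*-algebra $A$ satisfies $H^n_{cb}(A,A)=0$ for all $n\ge1$ if and only if all its derivations are inner. Equivalently, $A$ is a finite direct sum of simple algebras and homogeneous algebras of finite degree.*

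A *triple derivation* is a linear map satisfying the Leibniz rule for $\{a,b,c\}=\frac12(ab^*c+cb^*a)$.

**Theorem C.** *Let $\mathcal D$ denote either the derivations or the triple derivations of $A$. There is a universal constant $K_1$ such that, for every simple unital C\*-algebra $A$ and every bounded linear $T:A\to A$,*
$$
\inf_{\delta\in\mathcal D}\|T-\delta\|\le K_1\sup_{\|a\|\le1}\ \inf_{\delta\in\mathcal D}\|Ta-\delta a\|. \tag{1}
$$
*If $A_0$ is the CAR algebra or $\mathcal O_2$, then no constant works for $A_0\otimes\mathcal K$ or for its unitization. These algebras have nonzero $H^2$ and $H^2_{cb}$.*

Thus neither simplicity nor the unit can be dropped from Theorems A and C.

**Corollary D.** *There is a universal $\varepsilon_0>0$ with the following properties, for $A$ simple and unital and $B$ any C\*-algebra.*

1. *If the completely bounded Banach–Mazur distance between $A$ and $B$ is less than $1+\varepsilon_0$, then $B\cong A$.*
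2. *If $A$ is purely infinite and the ordinary Banach–Mazur distance is less than $1+\varepsilon_0$, then $B\cong A$ or $B\cong A^{op}$.*

The conclusion of (1) was known for separable nuclear C\*-algebras and for von Neumann algebras [RR].

**Scope.** Theorem A(3), and hence inequality (1), uses the preprints [O1, O2] through two statements recorded in Section 5. They are not needed when $A$ is nuclear or purely infinite. The other results are independent of them. I do not settle whether the *bounded* groups $H^n(A,A)$, $n\ge3$, vanish for every simple unital $A$.

**Method.** We average a cochain over columns in $A$, as Christensen and Sinclair do for von Neumann algebras. The new point is that each failure of an approximate locality condition lets us lower a nonnegative invariant by a fixed amount. A finite average is therefore approximately local, and no weak\* limit is needed.

## 2. Preliminaries

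Cochains are bounded multilinear maps, with differential
$$
\begin{aligned}
\partial\psi(a_1,\dots,a_{n+1})={}&a_1\psi(a_2,\dots,a_{n+1})+\sum_{j=1}^n(-1)^j\psi(\dots,a_ja_{j+1},\dots)\\
&+(-1)^{n+1}\psi(a_1,\dots,a_n)a_{n+1}.
\end{aligned}
$$
In degree zero, $\partial h(a)=ah-ha$. Cohomology is kernel modulo image, without taking closures.

We use the same letter for a multilinear map and its amplifications to composable rectangular matrices:
$$
F(X_1,\dots,X_n)_{ij}=\sum_{k_1,\dots,k_{n-1}}F\big((X_1)_{ik_1},\dots,(X_n)_{k_{n-1}j}\big).
$$
The supremum of their norms is $\|F\|_{cb}$. The cochains for which it is finite define $H^n_{cb}$. We write $1_p\otimes X$ for the block diagonal matrix with $p$ copies of $X$.

For a finite column $s$ over $A$, put
$$
F^s(a_1,\dots,a_n)=s^*F(sa_1,a_2,\dots,a_n)=\sum_i s_i^*F(s_ia_1,a_2,\dots,a_n).
$$
Call $s$ a *unit column* if $s^*s=1$. In that case $\|F^s\|_{cb}\le\|F\|_{cb}$. If $s$ has length $p$, then $(F^t)^s=F^{(1_p\otimes t)s}$.

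Let $\varphi$ be an $n$-cocycle and put $\chi_s=\varphi^s(1,\cdot,\dots,\cdot)$. Expanding $\sum_i s_i^*\partial\varphi(s_i,a_1,\dots,a_n)=0$ gives
$$
s^*s\,\varphi(a)-\partial\chi_s(a)=\varphi^s(a)-a_1\chi_s(a_2,\dots,a_n), \tag{2}
$$
where $a=(a_1,\dots,a_n)$.

The first lemma is a known quantitative form of the principle behind local derivation theorems [AEV, SF]. We include a proof.

**Lemma 1.** *Let $\beta$ be a bounded bilinear map from $B\times B$ to a Banach space, where $B$ is a C\*-algebra. Suppose $\|\beta(x,y)\|\le\varepsilon\|x\|\|y\|$ whenever $xy=0$. Then, for all $x,b,y\in B$,*
$$
\|\beta(xb,y)-\beta(x,by)\|\le8\varepsilon\|x\|\|b\|\|y\|.
$$

*Proof.* We may take $\beta$ scalar-valued and $x,y$ contractions. Every bounded operator $B\to B^*$ is weakly compact [Ak], so $\beta$ extends to a separately weak\* continuous form on $B^{**}$.

Let $0\le b\le1$ and $p=1_{(t,\infty)}(b)$. Choose continuous $[0,1]$-valued functions $f_k\to1_{(t,\infty)}$ and $g_l\to1_{(-\infty,t]}$ pointwise, with $f_kg_l=0$ for $l\ge k$. Apply the hypothesis to $xf_k(b)$ and $g_l(b)y$. Letting $l\to\infty$ and then $k\to\infty$ gives $|\beta(xp,(1-p)y)|\le\varepsilon$. Similarly, $|\beta(x(1-p),py)|\le\varepsilon$. Hence
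$$
|\beta(xp,y)-\beta(x,py)|\le2\varepsilon.
$$
Since $b$ is a norm limit of averages of such projections, the same bound holds for $b$. Scalars contribute nothing to the difference, so we get $4\varepsilon$ for self-adjoint contractions and $8\varepsilon$ in general. ∎

**Lemma 2.** *Let $x,y$ belong to a unital C\*-algebra $B$, with $\|x\|\le1$ and $\|xy\|>\varepsilon$. There is a nonzero $z\in x^*B$ such that $z^*yy^*z\ge\varepsilon^2z^*z$.*

*Proof.* The element $h=x(yy^*-\varepsilon^2)x^*$ dominates $xyy^*x^*-\varepsilon^2$, so $h_+\ne0$. For $z=x^*h_+$ we have $z^*(yy^*-\varepsilon^2)z=h_+^3$, which is positive and nonzero. ∎

We also use a standard consequence of simplicity. If $A$ is simple and unital and $0\ne z\in M_m(A)$, there are $w_1,\dots,w_r\in M_{m,1}(A)$ with
$$
\sum_l w_l^*z^*zw_l=1. \tag{3}
$$

## 3. Completely bounded cohomology

**Proposition 3.** *Let $A$ be simple and unital, let $F:A^n\to A$ be completely bounded, and let $\varepsilon>0$. There is a unit column $s$ such that*
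$$
(a_1,\dots,a_n)\longmapsto F^s(a_1,\dots,a_n)-a_1F^s(1,a_2,\dots,a_n)
$$
*has completely bounded norm at most $8\varepsilon$.*

*Proof.* Call a completely bounded map $G:A^n\to A$ *$\varepsilon$-local* if $\|xG(a_1,\dots,a_n)\|\le\varepsilon$ for every $m$ and all contractions $x,a_j\in M_m(A)$ with $xa_1=0$.

Let $\gamma(G)$ be the supremum of the numbers $c\ge0$ such that
$$
s^*G(X)G(X)^*s\ge c1 \tag{4}
$$
for some unit column $s$ and some tuple $X=(X_1,\dots,X_n)$ of contractive matrices of compatible sizes. Clearly $0\le\gamma(G)\le\|G\|_{cb}^2$.

**Claim.** *If $G$ is not $\varepsilon$-local, there is a unit column $t$ with $\gamma(G^t)\le\gamma(G)-\varepsilon^2$.*

Choose $x,a_1,\dots,a_n\in M_m(A)$ violating locality, and put $y=G(a_1,\dots,a_n)$. Lemma 2 gives $z\ne0$ with $z^*a_1=0$ and $z^*yy^*z\ge\varepsilon^2z^*z$. Take $w_1,\dots,w_r$ as in (3), and stack the columns $zw_l$ into a unit column $t$. With $b_j=1_r\otimes a_j$, we have
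$$
t^*b_1=0,\qquad t^*G(b)G(b)^*t\ge\varepsilon^21. \tag{5}
$$

Suppose that $s,X,c$ satisfy (4) for $G^t$, and that $s$ has length $p$. Put $\tilde t=1_p\otimes t$ and $\tilde b_j=1_p\otimes b_j$, and define
$$
s'=\tilde t s,\qquad X_1'=\begin{bmatrix}\tilde tX_1&\tilde b_1\end{bmatrix},\qquad X_j'=X_j\oplus\tilde b_j\quad(j\ge2).
$$
Then $s'$ is a unit column. By (5),
$$
X_1'^*X_1'=X_1^*X_1\oplus\tilde b_1^*\tilde b_1,
$$
so every $X_j'$ is a contraction. Moreover,
$$
s'^*G(X')=\begin{bmatrix}s^*G^t(X)& s^*\big(1_p\otimes t^*G(b)\big)\end{bmatrix}.
$$
This row times its adjoint is at least $(c+\varepsilon^2)1$. Thus $\gamma(G)\ge c+\varepsilon^2$, proving the claim.

Starting from $F$, the claim can be applied at most $\|F\|_{cb}^2/\varepsilon^2$ times in succession. Hence $F^s$ is $\varepsilon$-local for some unit column $s$. For contractions $a_2,\dots,a_n\in M_m(A)$, apply Lemma 1 to $\beta(x,y)=xF^s(y,a_2,\dots,a_n)$. Its conclusion with $x=y=1$ and $b=a_1$ is the required estimate. ∎

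**Proof of Theorem A(1).** Let $\varphi_0=\varphi$ be a completely bounded cocycle. Proposition 3 and (2) give an $A$-valued cochain $\psi_0$ such that
$$
\|\psi_0\|_{cb}\le\|\varphi_0\|_{cb},\qquad \|\varphi_0-\partial\psi_0\|_{cb}\le\tfrac12\|\varphi_0\|_{cb}.
$$
Repeat with the cocycles $\varphi_{k+1}=\varphi_k-\partial\psi_k$. The series $\psi=\sum_k\psi_k$ converges in completely bounded norm. It satisfies $\partial\psi=\varphi$ and $\|\psi\|_{cb}\le2\|\varphi\|_{cb}$. ∎

## 4. Bounded cocycles

For bounded cochains, we replace the direct sums above by orthogonal hereditary subalgebras.

**Lemma 4.** *Let $A$ be unital, let $n\ge2$, and let $F:A^n\to A$ be bounded. Let $C_1,\dots,C_N$ be mutually orthogonal hereditary subalgebras, where $N\varepsilon^2>\|F\|^2$. There are an index $k$ and a nonzero closed right ideal $R$ such that*
$$
\|x^*F(a_1,\dots,a_n)\|\le\varepsilon
$$
*for all contractions $x\in R$, $a_1\in R\cap\overline{AC_k}$ and $a_2,\dots,a_n\in C_k$ with $x^*a_1=0$.*

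*Proof.* Suppose not, and start with $R_1=A$. Given $R_k$, choose $x_k,a_1^k,\dots,a_n^k$ violating the conclusion for $(k,R_k)$. Put $y_k=F(a_1^k,\dots,a_n^k)$. Apply Lemma 2 to $x_k^*$ and $y_k$, obtaining $z_k\in x_kA$. The right ideal $R_{k+1}=\overline{z_kA}\subseteq R_k$ is nonzero, and
$$
z^*a_1^k=0,\qquad z^*y_ky_k^*z\ge\varepsilon^2z^*z\qquad(z\in R_{k+1}). \tag{6}
$$

For each $j$ and all $k\ne l$, we have $(a_j^k)^*a_j^l=0=a_j^k(a_j^l)^*$. This follows from the orthogonality of the $C_k$ and, for $j=1$, from (6). Thus every signed sum $\sum_k\pm a_j^k$ is a contraction.

Fix signs $\lambda_k$, and average over independent random signs $\omega_{jk}$:
$$
\sum_k\lambda_ky_k=\mathbb E\,F\Big(\sum_k\lambda_k\omega_{2k}\cdots\omega_{nk}a_1^k,\ \sum_k\omega_{2k}a_2^k,\ \dots,\ \sum_k\omega_{nk}a_n^k\Big).
$$
Hence $\|\sum_k\lambda_ky_k\|\le\|F\|$. Averaging over the $\lambda_k$ gives $\sum_ky_ky_k^*\le\|F\|^2$. Summing (6) with $z=z_N$ now gives $N\varepsilon^2\le\|F\|^2$, a contradiction. ∎

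**Proposition 5.** *Let $A$ be simple, unital and infinite-dimensional. Let $\varphi:A^n\to A$ be a bounded cocycle, $n\ge2$, and let $\varepsilon>0$. There are a nonzero hereditary subalgebra $C$ and a cochain $\chi:A^{n-1}\to A$, with $\|\chi\|\le\|\varphi\|$, such that*
$$
\|c_0\,(\varphi-\partial\chi)(c_1,\dots,c_n)\|\le8\varepsilon
$$
*for all contractions $c_0,\dots,c_n\in C$.*

*Proof.* The algebra $A$ contains arbitrarily many nonzero mutually orthogonal hereditary subalgebras. Obtain $R$ and $C_k$ from Lemma 4. By simplicity there is an element $w=rc$ of norm one, with $r\in R$ and $c\in C_k$. Put
$$
v=w\max(w^*w,\tfrac12)^{-1/2},
$$
and let $C\subseteq C_k$ be the hereditary subalgebra generated by $(w^*w-\frac12)_+$. Then $v$ is a contraction in $R\cap\overline{AC_k}$, and $v^*v$ acts as a unit on $C$. Set $\chi=v^*\varphi(v,\cdot,\dots,\cdot)$.

On the C\*-algebra $B=R\cap R^*$, the map $\beta(x,y)=x\varphi(yv,c_2,\dots,c_n)$ satisfies the hypothesis of Lemma 1. Apply that lemma with $b=vc_1v^*\in B$. Multiply on the left by $v^*$, and let $x,y$ run through an approximate unit of $B$. Since $vv^*\in B$, $bv=vc_1$ and $v^*b=c_1v^*$, we obtain
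$$
\|v^*\varphi(vc_1,c_2,\dots,c_n)-c_1\chi(c_2,\dots,c_n)\|\le8\varepsilon.
$$
Now use (2) with the one-entry column $v$, and multiply on the left by $c_0$. ∎

**Proof of Theorem A(2).** Degree one is Sakai's theorem, so let $n\ge2$. Apply Proposition 5 to a nonzero cocycle $\varphi$, with $8\varepsilon=\|\varphi\|/2$. The cocycle $\rho=\varphi-\partial\chi$ has norm at most $(n+2)\|\varphi\|$.

Since $A$ is purely infinite and simple, there is an isometry $t\in A$ with $tt^*\in C$. Put $\theta(a)=tat^*\in C$ and
$$
\rho'(a_1,\dots,a_n)=t^*\rho(\theta a_1,\dots,\theta a_n)t.
$$
Taking $c_0=tt^*$ shows that $\|\rho'\|\le\|\varphi\|/2$. Define the usual homotopy
$$
h(a_1,\dots,a_{n-1})=\sum_{j=0}^{n-1}(-1)^jt^*\rho(\theta a_1,\dots,\theta a_j,t,a_{j+1},\dots,a_{n-1}).
$$
Expand the identity
$$
\sum_{j=0}^n(-1)^jt^*\partial\rho(\theta a_1,\dots,\theta a_j,t,a_{j+1},\dots,a_n)=0.
$$
The terms with an argument $ta_j=\theta(a_j)t$ cancel in pairs. Since $t^*\theta(a)=at^*$, the remaining terms give $\rho-\rho'=\partial h$. Therefore
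$$
\|\varphi-\partial(\chi+h)\|\le\tfrac12\|\varphi\|,\qquad \|\chi+h\|\le(n+1)^2\|\varphi\|.
$$
Iterate and sum as in the proof of A(1). ∎

## 5. Degree two

We use the following statements. There is a universal constant $K$ such that, for every C\*-algebra $C$:

- **(I)** Every bounded 2-cocycle $\varphi:C^2\to C^{**}$ equals $\partial L$ for some $L:C\to C^{**}$ with $\|L\|\le K\|\varphi\|$.
- **(II)** Every bounded derivation $d:C\to B(H)$ relative to a \*-representation satisfies $\|d\|_{cb}\le K\|d\|$.

For (I), extend $\varphi$ to a cocycle of the same norm on $C^{**}$ [JKR], and use $H^2(M,M)=0$ for von Neumann algebras [O1, Theorem 1.1]. The constant is uniform by the open mapping theorem applied to $\ell^\infty$-direct sums.

For (II), the similarity theorem [O2, Theorem 1.1] and Kirchberg's equivalence [Ki] show that $d$ is implemented by an operator. The uniform commutator estimate [O2, Theorem 1.2] then gives the bound.

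For nuclear $C$, both statements follow from Haagerup's virtual diagonal of norm one [Ha]. We apply them only to hereditary subalgebras of $A$, which are nuclear if $A$ is.

Let $A$ be simple and unital, and let $q:A^{**}\to Q=A^{**}/A$ be the quotient map. With its quotient matrix norms, $Q$ is an operator $A$-bimodule. The Christensen–Effros–Sinclair theorem [BL, Theorem 3.3.1] gives a complete isometry $\Phi:Q\to B(H)$ and a \*-representation $\pi$ such that
$$
\Phi(a\xi b)=\pi(a)\Phi(\xi)\pi(b).
$$
In particular, (II) applies to derivations $A\to Q$.

The next lemma is inspired by the semicontinuity method of Olesen and Pedersen [OP].

**Lemma 6.** *If $h\in A^{**}$ and $\|q\partial h\|_{cb}<\eta$, there is $h'\in A^{**}$ with $q\partial h'=q\partial h$ and $\|h'\|\le16\eta$.*

*Proof.* The real and imaginary parts of $h$ satisfy the same hypothesis. It suffices to take $h$ self-adjoint and find $a\in A$ and a central $z\in A^{**}$ with $\|h-z-a\|\le8\eta$.

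Let $z_-$ be the largest self-adjoint central element below $h$, and $z_+$ the smallest above $h$. The set
$$
\Omega=\Big\{\sum_i s_i^*hs_i: s\text{ is a unit column over }A\Big\}
$$
is convex and lies between $z_-$ and $z_+$.

Both $z_\pm$ lie in its weak\* closure. Indeed, for $\delta>0$ the projection $p=1_{[0,\delta]}(h-z_-)$ has central support one, by maximality of $z_-$. Choose partial isometries $v_i\in A^{**}$ with $\sum v_i^*v_i=1$ and $v_iv_i^*\le p$. Then $\sum v_i^*hv_i$ is within $\delta$ of $z_-$. It lies in the weak\* closure of $\Omega$: approximate finite subcolumns strong\* by contractive columns $s$ over $A$, and append the entry $(1-s^*s)^{1/2}$. The argument for $z_+$ is symmetric.

Since $h-\sum s_i^*hs_i=s^*\partial h(s)$, every element of $h-\Omega$ has distance less than $\eta$ from $A$. Consider the bounded convex set
$$
S=\{a\in A_{sa}:\operatorname{dist}(a,h-\Omega)<\eta\}.
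$$
Its weak\* closure contains elements $k_\pm$ within $\eta$ of $h-z_\pm$. Also,
$$
h-z_+-\eta\le a\le h-z_-+\eta\qquad(a\in S). \tag{7}
$$

Put $w=z_+-z_-$ and $\lambda=\min\operatorname{sp}(w)$. Every $b\in S-S$ satisfies $b\le w+2\eta$. By simplicity, multiplication by the nonzero central projection $1_{[\lambda,\lambda+\delta]}(w)$ is a faithful representation of $A$. Letting $\delta\to0$, we obtain $b\le\lambda+2\eta$. Passing to weak\* limits gives
$$
w-2\eta\le k_--k_+\le\lambda+2\eta.
$$
Thus $w\le\lambda+4\eta$ and $k_--k_+\ge\lambda-2\eta$.

There exist $a,a'\in S$ with $a-a'\ge\lambda-3\eta$. Otherwise, separate $S-S$ from the interior of $\lambda-3\eta+A_+$ in $A_{sa}$. This gives a state that is at most $\lambda-3\eta$ on $S-S$, and hence on $k_--k_+$, which is impossible.

By (7),
$$
h-z_--8\eta\le h-z_++\lambda-4\eta\le a\le h-z_-+\eta.
$$
Take $z=z_-$. ∎

**Proof of Theorem A(3).** For matrix algebras, average over the unitary group. So assume that $A$ is infinite-dimensional, and let $\varphi$ be a 2-cocycle with $\|\varphi\|\le1$. By (I), $\varphi=\partial L$ for some $L:A\to A^{**}$ with $\|L\|\le K$. Then $D=qL$ is a derivation into $Q$.

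*Step 1: $D$ is a norm limit of inner derivations.* Given $\varepsilon>0$, take $C,\chi$ from Proposition 5. Write $C^{**}=pA^{**}p$. The map
$$
C\to C^{**},\qquad c\mapsto p(L-\chi)(c)p,
$$
has coboundary of norm at most $8\varepsilon$. By (I), it is within $8K\varepsilon$ of a derivation. By normal extension and the Kadison–Sakai theorem, that derivation is $\partial h$ for some $h\in C^{**}$.

Put $D'=D-q\partial h$. Since $q\chi=0$, we have $\|xD'(c)y\|\le8K\varepsilon$ for contractions $x,c,y\in C$. Let $P$ be the projection onto $\overline{\pi(C)H}$. Then $d(c)=P\Phi(D'(c))P$ is a derivation of $C$ of norm at most $8K\varepsilon$. By (II), $\|d\|_{cb}\le8K^2\varepsilon$.

Use (3) to choose a unit column $s$ with entries in $cA$, for some nonzero $c\in C$. For $a\in A$, the matrix $sas^*$ has entries in $C$. Since $P\pi(s_i)=\pi(s_i)$,
$$
\|s^*D'(sas^*)s\|=\|\pi(s)^*d(sas^*)\pi(s)\|\le8K^2\varepsilon\|a\|.
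$$
Put $g=s^*D'(s)\in Q$. The Leibniz rule and $D'(s^*s)=0$ give
$$
s^*D'(sas^*)s=D'(a)+ga-ag.
$$
Hence $\|D-\partial(qh+g)\|\le8K^2\varepsilon$.

*Step 2: construction of the primitive.* By Step 1, $D$ is the sum of a series of inner derivations whose norms have sum at most $2K$. By (II) and Lemma 6, each term $d$ has an implementer in $A^{**}$ of norm at most $17K\|d\|$. Summing these gives $D=q\partial h$ for some $h$ with $\|h\|\le34K^2$.

The map $\psi=L-\partial h$ therefore takes values in $A$. It satisfies $\partial\psi=\varphi$ and $\|\psi\|\le K+68K^2$. ∎

## 6. Proof of Theorem B

The next argument uses the partitions of unity familiar from Helemskii's work on projective ideals of $C(X)$, chosen continuously in the base point.

**Proposition 7.** *If $X$ is compact and metrizable and $Z=C(X)$, then $H^n(Z,Z)=H^n_{cb}(Z,Z)=0$ for all $n\ge1$.*

*Proof.* All derivations of $Z$ vanish, so let $n\ge2$. By the standard normalization, we may assume that the cocycle $\varphi$ vanishes whenever an argument is $1$.

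Choose a compatible metric $d\le1$. Choose continuous functions $g_j\ge0$ on $[0,1]$, for $j\ge0$, such that $g_j$ vanishes outside $(2^{-j-1},2^{-j+1})$ and $\sum_jg_j^2=1$ on $(0,1]$. For $x\in X$, write
$$
g_j^x=g_j(d(x,\cdot)),\qquad a^x=a-a(x)1,\qquad \varphi_x=\varphi(\cdots)(x).
$$
Define
$$
\psi(a_1,\dots,a_{n-1})(x)=-\sum_j\varphi_x(g_j^x,\ g_j^xa_1^x,\ a_2^x,\dots,a_{n-1}^x).
$$
Each term is continuous in $x$. Signed sums of the $g_j^x$ have norm at most $\sqrt2$. Averaging over signs bounds any finite sum of terms with $j\ge J$ by
$$
2\|\varphi\|\sup_{d(x,y)\le2^{1-J}}|a_1(y)-a_1(x)|\ \prod_{i=2}^{n-1}2\|a_i\|.
$$
So the series converges uniformly, and $\psi$ is a bounded normalized $Z$-valued cochain. If $\varphi$ is completely bounded, using the row $(g_j^x)_j$ and the column $(g_j^xa_1^x)_j$ gives $\|\psi\|_{cb}\le2^{n-1}\|\varphi\|_{cb}$.

By normalization, it suffices to check $\partial\psi=\varphi$ at $x$ for arguments that vanish at $x$. Sum the identities
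$$
\partial\varphi(g_j^x,g_j^xa_1,a_2,\dots,a_n)(x)=0.
$$
Their outer terms vanish, and $\sum_j(g_j^x)^2a_1=a_1$ in norm. The result is
$$
\varphi_x(a_1,\dots,a_n)=\sum_{i=1}^{n-1}(-1)^i\psi(\dots,a_ia_{i+1},\dots)(x),
$$
as required. ∎

We now prove Theorem B. Derivations of $A$ are implemented in $A^{**}$, so they are completely bounded. Hence $H^1_{cb}(A,A)=0$ exactly when all derivations are inner. For separable unital $A$, this is equivalent to the stated direct sum decomposition [E, AP].

Cohomology respects finite direct sums, and Theorem A(1) handles the simple summands. It remains to treat the section algebra $A$ of a locally trivial $M_k$-bundle over a compact metrizable space $X$.

Put $Z=C(X)$. As a $Z$-bimodule, $A$ is a direct summand of some $Z^r$. The inclusion and projection are completely bounded. Proposition 7 therefore gives $H^n_{cb}(Z,A)=0$ for $n\ge1$.

Consider the bar complex of Haagerup tensor products
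$$
P_n=A\otimes_hZ^{\otimes_h n}\otimes_hA,
$$
augmented onto $A\otimes_ZA$. As a complex of operator spaces, it is a direct summand of $r^2$ copies of the augmented bar complex of $Z$. It thus has a completely bounded contracting homotopy. Its terms are free operator $A$-bimodules, and the completely bounded bimodule maps $P_n\to A$ form the complex defining $H^n_{cb}(Z,A)$.

The tensor $k^{-1}\sum_{ij}e_{ij}\otimes e_{ji}$ is invariant under automorphisms of $M_k$, so it defines an element $e\in A\otimes_ZA$. The map $a\mapsto ae$ is a completely bounded bimodule section of the multiplication $A\otimes_ZA\to A$. By the comparison theorem for split free resolutions, these two maps lift to completely bounded chain maps
$$
\operatorname{Bar}(A)\longrightarrow P\longrightarrow\operatorname{Bar}(A)
$$
whose composite is homotopic to the identity. Hence $H^n_{cb}(A,A)$ is a retract of $H^n_{cb}(Z,A)=0$. ∎

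## 7. Proof of Theorem C

On a von Neumann algebra or a simple unital C\*-algebra, the triple derivations are exactly the maps
$$
\delta(a)=ha+ak,\qquad h^*=-h,\quad k^*=-k. \tag{8}
$$
Indeed, a triple derivation $\delta$ is bounded [BF]. By [M, Section 3], $\delta(1)$ is skew-adjoint, and subtracting Jordan multiplication by $\delta(1)$ leaves a \*-preserving Jordan derivation. This is a derivation [Si], and hence is inner. The converse is a direct calculation.

### The estimate

Let $\varepsilon$ exceed the supremum in (1). Subtracting an element of $\mathcal D$, we may assume that $\|T1\|\le\varepsilon$.

Every $\delta\in\mathcal D$ satisfies $x\delta(a)y=0$ when $xa=0=ay$. For such elements, therefore,
$$
\|xT(a)y\|\le\varepsilon\|x\|\|a\|\|y\|.
$$
Fix contractions $a,y$ with $ay=0$, and apply Lemma 1 to $(x,b)\mapsto xT(ba)y$. This gives
$$
\|(T(ba)-bT(a))y\|\le8\varepsilon\|b\|.
$$
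Now fix $b$ and apply Lemma 1 in the variables $(a,y)$. We get
$$
\|T(ba)-bT(a)-T(b)a+bT(1)a\|\le64\varepsilon\|a\|\|b\|.
$$
Thus $\|\partial T\|\le66\varepsilon$. By Theorem A(3) and Sakai's theorem,
$$
T=\psi+\partial c,\qquad c\in A,\quad \|\psi\|\le66K_0\varepsilon.
$$
This proves (1) for derivations.

For triple derivations, (8) shows that $u^*\delta(u)$ is skew-adjoint for every unitary $u$. Hence $\|\operatorname{Re}(u^*Tu)\|\le\varepsilon$. Writing $c_1=\operatorname{Re}c$, we obtain $\|c_1-u^*c_1u\|\le\varepsilon+\|\psi\|$. The Russo–Dye theorem gives $\|\partial c_1\|\le\varepsilon+\|\psi\|$. Since $\partial(c-c_1)$ is a triple derivation, (1) holds with $K_1=1+132K_0$.

### The counterexamples

The construction is modelled on Johnson's perturbation counterexample [J2] and on Brown's work on quasi-multipliers [Br].

Let $Y$ be the set of upper triangular contractions on $\ell^2$. It is compact and metrizable under entrywise convergence. Since $Y$ is a continuous image of the Cantor set, $C(Y)$ embeds unitally in $A_0$. Put $B=A_0\otimes\mathcal K$, $e_j=1\otimes e_{jj}$ and $p_m=e_1+\dots+e_m$.

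Fix $N\ge2$, and let $f(z)=\sum_{k=1}^{N-1}z^k/k$. The classical bound for sine sums gives $|\operatorname{Im}f|\le3$ on the unit circle. Let $g_m\in M_m(C(Y))\subset B$ be the upper left $m\times m$ corner of $y\mapsto f(y)$. These elements are uniformly bounded, and $\|\operatorname{Im}g_m\|\le3$ by unitary dilation. Triangularity gives $g_{m'}p_m=g_m$ for $m'\ge m$. Thus
$$
T(a)=\lim_m i(g_ma-ag_m^*)
$$
defines a completely bounded map $B\to B$.

The maps $a\mapsto i[\operatorname{Re}g_m,a]$ are both derivations and triple derivations. They show that the supremum in (1) is at most $6$. Also,
$$
\partial T(a,b)=-2\lim_m a(\operatorname{Im}g_m)b,
$$
so $\|\partial T\|_{cb}\le6$.

Let $\delta\in\mathcal D$. Passing to $B^{**}$, write $\delta(a)=ha+ak$, where either $k=-h$ or $h,k$ are skew-adjoint. Since $\delta(e_j)\in B$, both $e_lhe_j$ and $e_jke_l$ tend to zero as $l\to\infty$. In either case it follows that $e_jhe_l\to0$ as well. Choose $j_1<\dots<j_N$ so that, for $p=\sum_l e_{j_l}$, the off-diagonal part of $php$ has norm at most one.

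For a bounded linear map $S$ on $B$, put
$$
\Lambda(S)=\sum_l(p-e_{j_l})S(e_{j_l})e_{j_l}.
$$
This is the off-diagonal part of $\mathbb E[pS(u)u]$, where $u=\sum_l\pm e_{j_l}$. Hence $\|\Lambda(S)\|\le2\|S\|$. By the choice of indices, $\|\Lambda(\delta)\|\le1$.

Evaluate $\Lambda(T)$ at the point $y\in Y$ given by the backward shift on the coordinates $j_1,\dots,j_N$. Up to a factor $i$, the result is the strictly upper triangular matrix with entries $1/(l'-l)$ for $l<l'$. Testing on the constant unit vector shows that its norm is at least $\log N-1$. Therefore
$$
\inf_{\delta\in\mathcal D}\|T-\delta\|\ge\tfrac12(\log N-2).
$$
As $N$ is arbitrary, (1) fails for every constant. Since $\|\partial T\|_{cb}\le6$, the open mapping theorem also excludes $H^2(B,B)=0$ and $H^2_{cb}(B,B)=0$.

For the unitization, extend $T$ by $T(1)=0$. The two upper bounds become $12$ and $24$. Derivations and triple derivations of the unitization preserve $B$, so the lower bound is unchanged. ∎

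## 8. Proof of Corollary D

We use Johnson's perturbation theorem [J1, Theorem 2.1]. Suppose that all bounded 2-cocycles and 3-cocycles of a Banach algebra have primitives of norm at most $\kappa$ times their own. Then every associative product within $\delta(\kappa)>0$ of the original product gives an isomorphic algebra.

Ricard and Roydor [RR, Section 3] give the completely bounded version. They show that it implies assertion (1), with $\varepsilon_0$ depending only on the constants involved. Theorem A(1) supplies $\kappa=2$, proving (1).

Suppose (2) fails for every $\varepsilon_0$. Choose counterexamples $A_j,B_j$ and linear isomorphisms $T_j:A_j\to B_j$ with $\|T_j\|,\|T_j^{-1}\|\to1$. Along a free ultrafilter $\omega$, they induce a surjective isometry $T:A_\omega\to B_\omega$ between the ultraproducts.

The unit ball of $B_\omega$ has an extreme point, so $B_\omega$ is unital. Hence $B_j$ is unital for $\omega$-almost all $j$. By Kadison's isometry theorem [K1], $T$ is a unitary multiple of a Jordan \*-isomorphism. Lifting that unitary and adjusting the $T_j$, we may assume that $T$ is a Jordan \*-isomorphism.

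An ultraproduct of purely infinite simple algebras is simple. By Herstein's theorem [He], $T$ is therefore multiplicative or antimultiplicative. Replacing the $B_j$ by their opposites if necessary, we may assume that it is multiplicative.

The norm distance between the product $(a,b)\mapsto T_j^{-1}(T_ja\,T_jb)$ and the original product of $A_j$ now tends to zero along $\omega$. Theorem A(2) gives $\kappa=32$ in Johnson's theorem. So $A_j$ and $B_j$ are isomorphic as Banach algebras for $\omega$-almost all $j$. They are then \*-isomorphic by Gardner's theorem [G], a contradiction. ∎
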